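\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\slab}{\mathcal{S}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\MI}{\mathrm{I}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
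\DeclareMathOperator{\vam}{vam}
\DeclareMathOperator{\Area}{Area}

\title[Holographic entropy inequalities in dynamical spacetimes]{On the failure of holographic entropy inequalities in dynamical spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a static asymptotically anti-de Sitter spacetime, the areas of minimal surfaces anchored at infinity obey the linear inequalities that define the \emph{holographic entropy cone}. It has been conjectured that, under the null energy condition, the same inequalities hold for the extremal (Hubeny--Rangamani--Takayanagi) surfaces of dynamical spacetimes. We disprove this conjecture in every spacetime dimension at least four.

The counterexamples involve five boundary regions. They are smooth, $C^1$-close to anti-de Sitter space, and satisfy the dominant energy condition strictly. Each region in the violated inequality bounds exactly one extremal surface. The construction exploits the description of the null energy condition as concavity along individual null generators.

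In fact the areas approximate the V\'amos polymatroid. Hence the conditional forms of the Ingleton and Zhang--Yeung inequalities both fail. For four regions conditioned on a fifth, the only balanced inequalities that survive are the consequences of strong subadditivity.
\end{abstract}

\subjclass{53C50; 53C42, 83C47, 94A17}
\keywords{null energy condition, extremal surface, holographic entropy cone, Ingleton inequality}

\maketitle
\tableofcontents

\section{Introduction}

Spacelike surfaces of codimension two with zero mean curvature, or \emph{extremal surfaces}, link Lorentzian geometry to quantum information. According to Ryu--Takayanagi~\cite{RT} and Hubeny--Rangamani--Takayanagi~\cite{HRT}, their areas compute entanglement entropies of a quantum system on the conformal boundary. In a static spacetime these areas satisfy many more inequalities than general quantum entropies do. Whether the additional inequalities persist in dynamical spacetimes has been a basic question since their systematic study began in~\cite{Cone}.

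This paper answers the question in the negative. We obtain:
\begin{itemize}
\item A \emph{realization theorem}, which turns a semilinear elliptic system into a spacetime obeying the dominant energy condition, and the energies of its solutions into areas of extremal surfaces;
\item A \emph{counterexample}, in each dimension at least four, to a five-party inequality of the holographic entropy cone;
\item A \emph{classification}: among balanced inequalities for four regions conditioned on a fifth, nothing beyond strong subadditivity holds in general.
\end{itemize}

\subsection{Motivations}

\subsubsection*{Extremal surfaces and entropy}
Let $A$ be a region in a Cauchy surface of the conformal boundary of an asymptotically anti-de Sitter spacetime. Its \emph{HRT entropy} $S(A)$ is, up to a constant factor, the least area of an extremal surface that has boundary $\partial A$ and is homologous to $A$. The area is computed with a cutoff near infinity, and one is interested in combinations from which the cutoff can be removed. In the static case, all surfaces minimize area in a single Riemannian slice.

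\subsubsection*{The holographic entropy cone}
Given finitely many disjoint regions, the static entropies of their unions form a vector. These vectors fill a polyhedral cone, which is also the cone of minimum-cut functions of weighted graphs~\cite{Cone}. Its inequalities include strong subadditivity~\cite{HT} and monogamy of mutual information~\cite{HHM}. Further ones appear from five regions on~\cite{Cone,HC}.

We consider five disjoint regions $E,A_1,\dots,A_4$. For $I\subset\{1,2,3,4\}$ we write
\[
E_I:=E\cup\bigcup_{i\in I}A_i,\qquad S(I):=S(E_I),
\]
and for disjoint $J,J',K$ we set $\MI(J:J'|K):=S(JK)+S(J'K)-S(K)-S(JJ'K)$. Juxtaposition denotes union, and $K$ is omitted when empty. Thus every quantity is conditioned on $E$. Strong subadditivity says that $\MI(J:J'|K)\geq0$. Static entropies also satisfy the conditional form of Ingleton's inequality~\cite{Ing},
\begin{equation}\label{eq:ingleton}
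\MI(1:2)\leq \MI(1:2|3)+\MI(1:2|4)+\MI(3:4).
\end{equation}
We recall the proof in Proposition~\ref{P:static}.

\subsubsection*{Why the dynamical case is different}
The static proofs cut minimal surfaces along their intersections and reassemble the pieces. In a dynamical spacetime, the extremal surfaces of overlapping regions may be timelike separated, and then no slice contains them all. The conjecture under discussion states that the null energy condition (NEC) makes up for this:
\begin{quote}
\emph{Under the NEC, HRT entropies satisfy every inequality of the holographic entropy cone.}
\end{quote}
See~\cite{GGHH1,GGHH2,GHH} for recent discussions.

\subsection{Previous contributions on covariant entropy inequalities}
Wall~\cite{Wall} derived strong subadditivity and monogamy from the NEC with his maximin construction, which covers up to four regions. Rota and Weinberg~\cite{RW} showed that this method does not extend to the new five-party inequalities. Czech and Dong~\cite{CD} proved the inequalities given by contraction maps for three-dimensional spacetimes; see~\cite{GGHH1} for the role of the topology. Large regions at late times were studied in~\cite{BM}. Grado-White, Grimaldi, Headrick and Hubeny~\cite{GGHH2} showed that the conjecture would follow from a statement about timelike hypersurfaces.

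The work closest to ours is that of Grimaldi, Headrick and Hubeny~\cite{GHH}. They deform a central region along a light cone, so that the inequalities are saturated in the vacuum (cf.~\cite{CTT}), and then try to violate them by adding matter. They found no violation, and later work~\cite{CFWX,GHHS} proved that their test is always passed. We borrow the idea of deforming a central region in null directions, but we use \emph{both} null normals. We are not aware of an earlier counterexample to the conjecture.

\subsection{A counterexample from concavity along null generators}

\subsubsection*{The main result}
A family $c=(c_I)$ of sixteen real numbers is \emph{balanced} if $\sum_Ic_I=0$ and $\sum_{I\ni i}c_I=0$ for each $i$. For a set function $\mathsf f$ we put $c(\mathsf f):=\sum_Ic_I\mathsf f(I)$. Every combination of the quantities $\MI(J:J'|K)$ is balanced. The \emph{V\'amos polymatroid} is the set function
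\[
\vam(I):=\begin{cases}0& I=\emptyset,\\ 2&|I|=1,\\ 3&|I|=2,\ I\neq\{3,4\},\\ 4&\text{otherwise.}\end{cases}
\]
In the next statement, $g_0$ is the anti-de Sitter metric on $M=\R^{n+2}$ and $\Omega$ is the usual conformal factor. An \emph{admissible} metric is asymptotically anti-de Sitter and satisfies the strict dominant energy condition, hence the NEC. Precise definitions are in Section~\ref{S:basics}.

\begin{theorem}\label{T:main}
Let $n\geq2$ and $\ve>0$. There exist an admissible metric $g$ on $M$ with $\|\Omega^2(g-g_0)\|_{C^1}<\ve$, a smooth spacelike Cauchy surface $\Sigma$ of the conformal boundary, disjoint regions $E,A_1,\dots,A_4\subset\Sigma$ and a number $Z>0$, such that the following hold.
\begin{enumerate}
\item Each $E_I$ is a ball with smooth boundary. There is exactly one extremal surface with boundary $\partial E_I$, and it is homologous to $E_I$ within a spacelike hypersurface.\item For every balanced $c$, the combination $c(S)$ is finite, does not depend on the defining function used for the cutoff, and satisfies
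\[
|Z\,c(S)-c(\vam)|\leq\ve\sum_I|c_I|.
\]
\end{enumerate}
\end{theorem}

\subsubsection*{The mechanism}
We use the concavity along null generators given by Raychaudhuri's equation, a property emphasized by Cavalletti, Manini and Mondino~\cite[Secs.~4 and~6]{CMM}. They show that the NEC on a null hypersurface is \emph{equivalent} to a family of one-dimensional conditions: along each generator, the $n$-th root of the area density is concave in the affine gauge. No relation between different generators is imposed. In particular, the density and the gauge may both be multiplied by positive functions that are constant along the generators. We need only the classical smooth version of this concavity, and the rescaling used below resembles theirs.

Near an extremal surface $Y$ of anti-de Sitter space there are two families of null generators, with gauges $u$ and $v$. We perturb the area density, at a small scale $\delta$, by $-\frac12\delta^2W(u/\delta,v/\delta,y)$, where $y\in Y$. Concavity along the generators asks that $W$ be convex in $u$ and in $v$ \emph{separately}. We show that adding $W_{uv}\geq0$ suffices for the dominant energy condition, up to errors that a very dilute static star absorbs. As $\delta\to0$, the extremal surfaces are described by
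\[
-Lu=W_v,\qquad -Lv=W_u,
\]
where $L$ is a weighted Laplacian on $Y$. (For the cooperative structure of such equations see~\cite{EF}.)

The regions $A_1,A_2$ displace the boundary in the direction $u$, and $A_3,A_4$ displace it in the direction $v$. Using the freedom to rescale density and gauges, we tune $W$ so that one mode of $L$ dominates. The rescaled areas then become $-G(a,b)$, where $a=|I\cap\{1,2\}|$, $b=|I\cap\{3,4\}|$, and $G$ is the Legendre transform of a separately concave function. Such functions $G$ can approximate $ab+(a-1)_+(1-b)_+$, which produces the V\'amos polymatroid.

Concavity along generators is used a second time, to exclude all competing extremal surfaces. That part is a sliding argument in the spirit of~\cite{Wall,EW}.

\subsection{Applications}
In Section~\ref{S:applications} we deduce the following.
\begin{itemize}
\item \emph{The conjecture is false} in every dimension $n+2\geq4$, since~\eqref{eq:ingleton} is violated. The conditional Zhang--Yeung inequality, which holds for all classical random variables, is violated as well (Corollary~\ref{C:false}).
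\item \emph{Only strong subadditivity survives} among the balanced inequalities for the sixteen entropies $S(E_I)$ (Corollary~\ref{C:classification}).
\end{itemize}
Remark~\ref{R:scope} describes the limits of these statements.

\section{Basics on asymptotically anti-de Sitter spacetimes}\label{S:basics}

Fix $n\geq2$. On $M=\R\times\R^{n+1}$ let
\[
g_0=-(1+r^2)\,\de\tau^2+\frac{\de r^2}{1+r^2}+r^2g_{S^n},\qquad \Omega=(1+r^2)^{-1/2}.
\]
Then $\Omega^2g_0=-\de\tau^2+g_{S^{n+1}}$, where $\R^{n+1}$ is identified with the upper hemisphere and $\Omega$ with the height. Adding the equator gives the conformal completion $\overline M$, with boundary $\partial M=\R\times S^n$. Norms on $\overline M$ refer to $\de\tau^2+g_{S^{n+1}}$.

\begin{definition}[Admissible metric]
A metric $g$ on $M$ is \emph{admissible} if:
\begin{itemize}
\item $\Omega^2(g-g_0)=\Omega^{n+1}B$, with $B$ smooth on $\overline M$ and $|\Omega^{n+1}B|\leq1/10$;
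\item the stress tensor $T_g:=\Ric_g-\frac12\Scal_g\,g-\frac{n(n+1)}2g$ satisfies $T_g(X,X')>0$ for all non-zero future causal vectors $X,X'$ at the same point.
\end{itemize}
\end{definition}

In particular $\Ric_g>0$ on null vectors. By reflection across $\partial M$, the metric $\Omega^2g$ extends to a globally hyperbolic $C^2$ metric on the double $\R\times S^{n+1}$, in which $\partial M$ is totally geodesic. We denote by $\leq$ and $\ll$ the causal and chronological relations of the double. The first is closed and the second is open. We use standard causality theory for $C^2$ metrics, as in~\cite{Min}.

\begin{definition}[Extremal surface]
An \emph{extremal surface} is a non-empty, smooth, properly embedded, spacelike $n$-dimensional submanifold $\Gamma\subset M$ without boundary, with zero mean curvature vector and with compact closure $\overline\Gamma$ in $\overline M$. We write $\partial\Gamma:=\overline\Gamma\cap\partial M$.
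\end{definition}

Suppose that each $\partial E_I$ bounds a unique extremal surface $\gamma_I$. Given a smooth defining function $\Omega'$ of $\partial M$, we set
\begin{equation}\label{eq:cS}
c(S):=\lim_{\lambda\downarrow0}\sum_Ic_I\Area_g\big(\gamma_I\cap\{\Omega'\geq\lambda\}\big),
\end{equation}
provided that the limit exists.

\subsection{Coordinates adapted to an extremal surface}
Let $Y=\{y=(y',z)\in S^n:z>0\}$, with its round metric $\sigma$ and connection $\nabla$. To $(t,x,y)\in\R^2\times\overline Y$ we associate the point
\begin{equation}\label{eq:chart}
\left(\arctan\frac{\sinh t}{\cosh x},\ \frac{(\sinh x,\,y\cosh t)}{\sqrt{\sinh^2x+\cosh^2t}}\right)\in\overline M .
\end{equation}
In the quadric model of anti-de Sitter space in $\R^{2,n+1}$, this is the point with coordinates $z^{-1}(\cosh x/\cosh t,\tanh t,\sinh x/\cosh t,y')$. It follows that
\[
z^2g_0=\bb+\sigma,\qquad \bb:=\frac{\de u\,\de v}{\cosh^2t},\qquad u:=x+t,\quad v:=x-t .
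\]
We write $w=(u,v)$. Let $o_\pm\in\partial M$ be the points with $\tau=0$ and spherical component $(\pm1,0)$. The map~\eqref{eq:chart} is a diffeomorphism onto the set of points causally unrelated to both $o_+$ and $o_-$ for $\Omega^2g_0$. This set is causally convex for $\Omega^2g_0$.

We work in the slab $\slab:=\{|t|\leq1\}\subset\R^2\times\overline Y$. There, the map~\eqref{eq:chart} and the function $\Omega/z$ have bounded derivatives of all orders. Points of $\slab$ tend uniformly to $o_\pm$ as $x\to\pm\infty$.

\subsection{A dilute star}
The following background is an Einstein cluster~\cite{Ein} with negative cosmological constant.

\begin{lemma}\label{L:star}
For small $\eta>0$ there is a static, spherically symmetric, admissible metric $g_\eta$ such that:
\begin{enumerate}
\item $\Omega^2(g_\eta-g_0)=\eta\,\Omega^{n+1}B_\eta$, with $B_\eta$ smooth on $\overline M$ and smooth in $\eta$ up to $\eta=0$;
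\item in a static orthonormal frame, $T_{g_\eta}=\operatorname{diag}(\rho,0,p,\dots,p)$, where $\rho=\eta e^{-r^2}$ and $|p|\leq\frac34\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $g_\eta=-N^2\de\tau^2+Q^{-1}\de r^2+r^2g_{S^n}$, where
\[
Q=1+r^2-\frac{2}{nr^{n-1}}\int_0^rs^n\rho\,\de s,\qquad N^2=Qe^{2\nu},\qquad \nu=-\int_r^\infty\frac{s\rho}{nQ}\,\de s .
\]
These are smooth even functions of $r$, and $Q(0)=1$. At infinity, $g_\eta$ agrees with a Schwarzschild--anti-de Sitter metric to infinite order. This gives~(1).

The energy density is $\frac n{2r^n}(r^{n-1}(1+r^2-Q))'=\rho$. The radial pressure satisfies $\rho+p_r=nQ\nu'/r$, so $p_r=0$. The Bianchi identity then gives $p=\rho\,rN'/(nN)$. Since $rN'/N=r^2/(1+r^2)+O(\eta)$ uniformly and $n\geq2$, we obtain~(2). Admissibility follows from~(1) and~(2).
\end{proof}

Two consequences will be used repeatedly. On $\slab$, the tensor $z^2(g_\eta-g_0)$ is $\eta z^{n+1}$ times a tensor whose derivatives of each order are bounded uniformly in $\eta$. Moreover, $w\mapsto-w$ is an isometry of $g_\eta$, so its fixed set $\{w=0\}$ is totally geodesic.

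\section{The geometry of extremal surfaces}

In this section $g$ is admissible. Consider a smooth null hypersurface and an affinely parametrized generator $\mathsf c$, and let $h>0$ be the area density along $\mathsf c$. Raychaudhuri's equation gives the strict form of the concavity in~\cite[Sec.~6.2]{CMM}:
\begin{equation}\label{eq:concave}
(h^{1/n})''\leq-\tfrac1n\Ric(\dot{\mathsf c},\dot{\mathsf c})\,h^{1/n}<0 .
\end{equation}
Equivalently, the expansion $\theta=h'/h$ satisfies $\theta'\leq-\theta^2/n-\Ric(\dot{\mathsf c},\dot{\mathsf c})$. The next lemma adapts arguments from~\cite{Gal,GW,Wall}.

\begin{lemma}[No null contact]\label{L:contact}
Let $\Gamma_1,\Gamma_2$ be extremal surfaces such that no point of $\overline\Gamma_1$ chronologically precedes a point of $\overline\Gamma_2$. If $p\in\overline\Gamma_1$, $q\in\overline\Gamma_2$, $p\leq q$ and $p\neq q$, then a causal curve contained in $\partial M$ joins $p$ to $q$.
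\end{lemma}

\begin{proof}
The two points are joined by an achronal null geodesic $\mathsf c$ of the double. If $\mathsf c$ is somewhere tangent to $\partial M$, it lies in $\partial M$. Suppose it is nowhere tangent. It cannot cross $\partial M$ at an interior parameter, since folding it into $\overline M$ would give a broken null geodesic and hence $p\ll q$.

We may therefore assume that the interior of $\mathsf c$ lies in $M$, and parametrize it as a $g$-geodesic. The affine parameters of $g$ and $\Omega^2g$ differ by the factor $\Omega^{-2}$, so $\mathsf c$ is complete towards any endpoint on $\partial M$. Let $o=\mathsf c(0)$ be an interior point.

We claim that near $o$ there is a smooth null hypersurface $\mathcal H_1\subset J^+(\overline\Gamma_1)$ containing $\mathsf c$, with expansion $\theta_1(o)<0$.

If $p\in M$, the hypothesis forces $\mathsf c$ to be normal to $\Gamma_1$ and to have no focal point before $q$. Let $\mathcal H_1$ be generated by the nearby normal null geodesics. Extremality gives $h'=0$ at $p$, so $\theta_1(o)<0$ by~\eqref{eq:concave}.

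If $p\in\partial M$, let $\mathcal H_1$ be the light cone of $\mathsf c(-s)$, with $s>1$. It is smooth along $\mathsf c$ by achronality. Concavity gives $\theta_1\leq n/(s-1)$ at $\mathsf c(-1)$. Hence
\[
\theta_1(o)\leq\frac n{s-1}-\int_{-1}^0\Ric(\dot{\mathsf c},\dot{\mathsf c}),
\]
which is negative for large $s$. This proves the claim.

Reversing time, we find $\mathcal H_2\subset J^-(\overline\Gamma_2)$ with future expansion $\theta_2(o)>0$. The two hypersurfaces are tangent at $o$. By the hypothesis, $\mathcal H_2$ lies weakly to the past of $\mathcal H_1$ near $o$. Comparing second fundamental forms gives $\theta_2(o)\leq\theta_1(o)$, a contradiction.
\end{proof}

\begin{lemma}[No touching]\label{L:touch}
Let $\Gamma,\gamma$ be extremal surfaces such that no point of one is chronologically related to a point of the other. Let $p\in\Gamma\cap\gamma$. Assume that, near $p$, $\Gamma$ lies weakly on one side of a timelike hypersurface containing $\gamma$. Then $\Gamma=\gamma$ near $p$.
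\end{lemma}

\begin{proof}
Use normal exponential coordinates $(y,\xi^1,\xi^2)$ around $\gamma$, in a null frame for which the squared length of a normal vector is $\xi^1\xi^2$. Points with $\xi^1\xi^2<0$ are chronologically related to $\gamma$. The timelike hypersurface separates the two remaining quadrants. After a change of sign we thus have $\xi^1,\xi^2\geq0$ on $\Gamma$ near $p$. Both functions vanish at $p$, so $\Gamma$ is tangent to $\gamma$ there and is locally a graph $\xi(y)$.

The equation of extremal graphs has the form $a^{ij}\partial_{ij}\xi=\mathsf B(y,\xi,\partial\xi)$, where $a^{ij}$ is the inverse of the induced metric and $\mathsf B$ is smooth. Since $\gamma$ is extremal, $\mathsf B(y,0,0)=0$. Therefore
\[
|a^{ij}\partial_{ij}\xi|\leq C(|\xi|+|\partial\xi|).
\]
Suppose that $\xi$ vanishes to finite order at $p$. The components of its leading Taylor polynomial are then non-negative, vanish at the origin, and are annihilated by $a^{ij}(p)\partial_{ij}$. By the strong maximum principle they are zero, which is absurd. So $\xi$ vanishes to infinite order. Aronszajn's unique continuation theorem~\cite{Aro}, which applies to systems of inequalities of the displayed form, gives $\xi=0$ near $p$.
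\end{proof}

\section{A model problem on the hemisphere}\label{S:model}

\subsection{Linear theory}
On $Y$ consider
\[
\mm:=z^{-n}\,\mathrm{vol}_\sigma,\qquad L:=z^n\operatorname{div}(z^{-n}\nabla\,\cdot\,)=(1-z^2)\partial_z^2-\frac nz\,\partial_z+\frac{\Delta_{S^{n-1}}}{1-z^2}.
\]
Let $C^{j,1/2}$ denote the uniform H\"older spaces of the hyperbolic metric $z^{-2}\sigma$, and put
\[
\X:=z^{n+1/2}C^{2,1/2},\qquad \Z:=z^{n-1/2}C^{0,1/2}.
\]
We use the same symbols for vector-valued functions. Tensors are viewed as such functions through $S^n\subset\R^{n+1}$. The space $\Z$ is an ideal in the algebra $C^{0,1/2}$ and is contained in $L^1(\mm)$. The jet map $J\xi:=(\xi,\nabla\xi,z\nabla^2\xi)$ is bounded from $\X$ to $\Z$.

\begin{lemma}\label{L:linear}
The operator $zL:\X\to\Z$ is an isomorphism. Every $\psi\in C^\infty(\partial Y)$ has a unique continuous extension $H$ with $LH=0$. Its gradient is bounded, and is $O(z^{n-1/2})$ outside any neighborhood of $\supp\psi$. If $P\in C^\infty(\overline Y)$ extends $\psi$ and $zLP=O(z^n)$, then $H-P\in\X$.
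\end{lemma}

\begin{proof}
We have $zL(z^{n+1/2})\leq-z^{n-1/2}$. Given $\mathsf h\in\Z$, solve $zL\xi=\mathsf h$ on $\{z>\lambda\}$ with zero boundary values. The maximum principle gives $|\xi|\leq\|\mathsf h\|_\Z\, z^{n+1/2}$. By Schauder estimates on hyperbolic unit balls we can let $\lambda\to0$, and we get a solution with $\|\xi\|_\X\leq C\|\mathsf h\|_\Z$. The uniqueness statements follow from the maximum principle.

For a function $e$ on $S^{n-1}$ we have $zL(z^je)=j(j-1-n)z^{j-1}e+O(z^j)$. Hence there is a polynomial $\psi+z^2e_2+\dots+z^ne_n$ whose image under $zL$ is $O(z^n)$ and whose coefficients are supported in $\supp\psi$. Cutting it off in $z$ gives a function $P$ as in the statement, supported in any prescribed neighborhood of $\supp\psi$. For every $P$ as in the statement, $H=P-\xi$, where $\xi\in\X$ solves $zL\xi=zLP$.
\end{proof}

If $\xi\in\X$ and $\xi'$ has bounded gradient, then integration by parts in $\int\langle\nabla\xi,\nabla\xi'\rangle\,\de\mm$ produces no boundary term. Indeed, the term on $\{z=\lambda\}$ is $O(\lambda^{1/2})$.

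\subsection{Models and their energies}

\begin{definition}[Model]
A \emph{model} consists of non-negative, non-zero functions $\psi_1,\dots,\psi_4\in C^\infty(\partial Y)$ with disjoint supports, and of a smooth function $W(u,v,y)$ on $\R^2\times Y$ such that:
\begin{itemize}
\item $W$ vanishes for $y$ outside a compact subset of $Y$;
\item $W_u$, $W_v$ and each of their derivatives are bounded;
\item $W_{uu},W_{uv},W_{vv}\geq0$.
\end{itemize}
\end{definition}

The existence of four disjoint supports uses $n\geq2$. Let $H_i>0$ be the extension of $\psi_i$ given by Lemma~\ref{L:linear}. In the coordinates $(u,v)$ put $\ell_1=\ell_2=(1,0)$ and $\ell_3=\ell_4=(0,1)$. Let $\omega_I^0:=\sum_{i\in I}H_i\ell_i$, and define $\mathcal R_I:\X\to\Z$ by
\[
\mathcal R_I(\xi):=zL\xi+z\,(W_v,W_u)(\omega_I^0+\xi,\cdot\,).
\]

\begin{definition}[Regular model]
A model is \emph{regular} if each $\mathcal R_I$ has exactly one zero $\xi_I$, and the differential of $\mathcal R_I$ at $\xi_I$ is invertible. Writing $\omega_I=(u_I,v_I):=\omega_I^0+\xi_I$, its \emph{energy} is the set function
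\[
\En(I):=\int_Y\big(\langle\nabla u_I,\nabla v_I\rangle-W(\omega_I,y)\big)\,\de\mm .
\]
\end{definition}

The integral converges absolutely, because $|\nabla u_I||\nabla v_I|=O(z^{n-1/2})$ by Lemma~\ref{L:linear}.

\subsection{The V\'amos polymatroid as an energy}
Fix $\ve\in(0,1)$ and set
\[
\varrho(s):=\tfrac12\big(s+\sqrt{s^2+\ve^2}\big),\qquad G(a,b):=(1+\ve)\,ab+\varrho(a-1)\,\varrho(1-b).
\]
Then $s_+\leq\varrho(s)\leq s_++\ve/2$, $0<\varrho'<1$ and $\varrho''>0$. Put $a_I:=|I\cap\{1,2\}|$ and $b_I:=|I\cap\{3,4\}|$. Inspection of the nine pairs $(a_I,b_I)$ gives
\begin{equation}\label{eq:Gvam}
-G(a_I,b_I)=\vam(I)-2|I|+O(\ve).
\end{equation}

\begin{lemma}\label{L:legendre}
The map $(a,b)\mapsto(U,V):=(G_b,G_a)$ is a diffeomorphism of $\R^2$. The function $\Phi(U,V):=aV+bU-G(a,b)$ satisfies
\[
\Phi_V=a,\qquad\Phi_U=b,\qquad\Phi_{UU}<0,\qquad\Phi_{VV}<0 .
\]
Moreover, $\Phi_V\to\pm\infty$ as $U\to\pm\infty$, uniformly in $V$. The same holds with $U$ and $V$ exchanged.
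\end{lemma}

\begin{proof}
With $k=s/\sqrt{s^2+\ve^2}$, we compute $\varrho\varrho''+(\varrho')^2=(2+3k-k^3)/4\leq1$. Both $G_{aa}$ and $G_{bb}$ are positive. The Cauchy--Schwarz inequality gives
\[
G_{ab}-\sqrt{G_{aa}G_{bb}}=1+\ve-\varrho'(a-1)\varrho'(1-b)-\sqrt{(\varrho\varrho'')(a-1)\,(\varrho\varrho'')(1-b)}\geq\ve .
\]
Hence $D:=G_{aa}G_{bb}-G_{ab}^2<0$. Furthermore,
\[
(1+\ve)a-\varrho(a-1)\leq U\leq(1+\ve)a,\qquad(1+\ve)b\leq V\leq(1+\ve)b+\varrho(1-b).
\]
All four bounds are increasing bijections of $\R$. So the map is a proper local diffeomorphism of the plane, and thus a diffeomorphism. We have $\de\Phi=a\,\de V+b\,\de U$, and the same bounds give the last assertion. Finally, $\Phi_{UU}=G_{aa}/D$ and $\Phi_{VV}=G_{bb}/D$.
\end{proof}

\begin{theorem}\label{T:model}
For every sufficiently small $\alpha>0$ there is a regular model with
\[
\En(I)=-\alpha\,G(a_I,b_I)+O(\alpha^2).
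\]
The implicit constant may depend on $\ve$, but not on $\alpha$.
\end{theorem}

\begin{proof}
\textbf{Step 1.} A zero mode.
Fix $0\leq f\in C_c^\infty(Y)$, not identically zero, and let $\varphi\in\X$ solve $-L\varphi=f$. Then $\varphi>0$. Normalize $f$ so that $\int f\varphi\,\de\mm=1$.

The operator $L':=L+f/\varphi$ annihilates $\varphi$, and we claim that $\varphi$ spans its kernel in $\X$. Let $L'\xi=0$ and $s:=\max_{\supp f}\xi/\varphi$. Then $s\varphi-\xi$ is $L$-superharmonic, tends to zero at $\partial Y$, and has an interior zero. Hence it vanishes identically.

The operator $zL':\X\to\Z$ is a compact perturbation of an isomorphism, so it is Fredholm of index zero. By integration by parts, its range is
\[
\Z_0:=\Big\{\mathsf h\in\Z:\int z^{-1}\mathsf h\,\varphi\,\de\mm=0\Big\}.
\]

Fix functions $\hat\psi_i$ as in the definition of a model. Normalize them so that their extensions satisfy $\int f\hat H_i\,\de\mm=1$. We take $\psi_i:=\alpha\hat\psi_i$.

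\smallskip
\textbf{Step 2.} The function $W$.
Let $B:=\max_{\supp f}\sum_i\hat H_i/\varphi$. By Lemma~\ref{L:legendre} there is $R>0$ such that
\begin{equation}\label{eq:R}
\pm\Phi_V>B+2\ \text{ if }\pm U\geq R,\qquad\pm\Phi_U>B+2\ \text{ if }\pm V\geq R .
\end{equation}
Put $F^0:=UV-\alpha\Phi$. For small $\alpha$, all three second derivatives of $F^0$ are positive on the square $[-R-\alpha,R+\alpha]^2$. On this square, $F^0_V$ attains its extrema on the sides $U=\pm(R+\alpha)$, and similarly for $F_U^0$. So~\eqref{eq:R} gives
\[
|F^0_U|,\,|F^0_V|\leq R':=R-\alpha(B+1)\qquad\text{on the square.}
\]

Let $\beta:\R\to[-R-\alpha,R+\alpha]$ be smooth, odd and non-decreasing. We require it to be the identity on $[-R,R]$, concave on $[0,\infty)$, and constant near infinity. Define
\[
F(U,V):=F^0(\beta(U),\beta(V))+R'|U-\beta(U)|+R'|V-\beta(V)| .
\]
This function is smooth and equals $F^0$ on $[-R,R]^2$. It satisfies
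\[
|F_U|\leq R'\beta'+R'(1-\beta')=R',\qquad F_{UU}=F^0_{UU}(\beta')^2+F^0_U\beta''+R'|\beta''|\geq0 .
\]
The same holds in $V$, and $F_{UV}\geq0$. We now rescale the density and the two gauges by functions of $y$:
\[
W(u,v,y):=f\varphi\,F(u/\varphi,v/\varphi).
\]
The functions $F_U,F_V$ are locally independent of $U$ for large $|U|$, and of $V$ for large $|V|$. Hence $W_u=fF_U$ and $W_v=fF_V$ have bounded derivatives of every order, and we have defined a model.

\smallskip
\textbf{Step 3.} Regularity.
Fix $I$ and write $\omega^0_I=\alpha(H',H'')$. Then $\int fH'\,\de\mm=a_I$ and $\int fH''\,\de\mm=b_I$. Let $(\xi',\xi'')$ be a zero of $\mathcal R_I$, and put
\[
U=(\alpha H'+\xi')/\varphi,\qquad V=(\alpha H''+\xi'')/\varphi .
\]
Since $|L\xi'|,|L\xi''|\leq R'f$, the maximum principle gives $|\xi'|,|\xi''|\leq R'\varphi$. Thus $|U|,|V|\leq R-\alpha$ on $\supp f$. The equations therefore read
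\begin{equation}\label{eq:LS}
L'\xi'=\alpha f\big(\Phi_V(U,V)-H'/\varphi\big),\qquad L'\xi''=\alpha f\big(\Phi_U(U,V)-H''/\varphi\big).
\end{equation}

Decompose $(\xi',\xi'')=(\bar U,\bar V)\varphi+\xi^\perp$, with $\bar U,\bar V\in\R$ and $\int f\xi^\perp\de\mm=0$. Fix a projection of $\Z$ onto $\Z_0$. For $\alpha\neq0$, the system~\eqref{eq:LS} is equivalent to the following pair of conditions:
\begin{enumerate}
\item[(a)] the equations~\eqref{eq:LS}, multiplied by $z$, hold after projection onto $\Z_0$;
\item[(b)] $\int\Phi_V(U,V)f\varphi\,\de\mm=a_I$ and $\int\Phi_U(U,V)f\varphi\,\de\mm=b_I$.
\end{enumerate}
Here~(b) comes from integrating~\eqref{eq:LS} against $\varphi$ and dividing by $\alpha$.

The system (a)--(b) is smooth in $\alpha$ up to $\alpha=0$. At $\alpha=0$ its only solution is $\xi^\perp=0$ and $(\bar U,\bar V)=(U_I,V_I):=(G_b,G_a)(a_I,b_I)$. This point lies in $(-R,R)^2$ by~\eqref{eq:R}. The linearization there is block triangular, and its diagonal blocks are invertible by Step~1 and Lemma~\ref{L:legendre}. The implicit function theorem thus gives, for small $\alpha>0$, a non-degenerate zero of $\mathcal R_I$. It is the only zero in a fixed neighborhood of $(U_I,V_I)\varphi$.

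Conversely, consider any zero of $\mathcal R_I$. The bound on $U,V$ and~(a) give $\|\xi^\perp\|_\X=O(\alpha)$. Then~(b) gives $(\bar U,\bar V)=(U_I,V_I)+O(\alpha)$. So the zero lies in that neighborhood, and the model is regular. We also obtain
\begin{equation}\label{eq:UV}
(U,V)=(U_I,V_I)+O(\alpha)\qquad\text{on }\supp f .
\end{equation}

\smallskip
\textbf{Step 4.} The energy.
Integrating by parts and using $LH'=LH''=0$, we get
\[
\int\langle\nabla u_I,\nabla v_I\rangle\,\de\mm=\alpha^2\int\langle\nabla H',\nabla H''\rangle\,\de\mm+\int(\varphi V-\alpha H'')\,f\,(U-\alpha\Phi_V)\,\de\mm .
\]
We subtract $\int W\,\de\mm=\int f\varphi\,(UV-\alpha\Phi)\,\de\mm$. The terms in $UV$ cancel, and~\eqref{eq:UV} yields
\[
\En(I)=\alpha\big(\Phi(U_I,V_I)-a_IV_I-b_IU_I\big)+O(\alpha^2)=-\alpha\,G(a_I,b_I)+O(\alpha^2).\qedhere
\]
\end{proof}

\section{From models to spacetimes}\label{S:realization}

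This section is devoted to the following result.

\begin{theorem}[Realization]\label{T:realization}
Fix a regular model with energy $\En$. For all small $\delta>0$ there are an admissible metric $g$ with $\|\Omega^2(g-g_0)\|_{C^1}=O(\delta)$, a smooth spacelike Cauchy surface $\Sigma\subset\partial M$, and disjoint regions $E,A_1,\dots,A_4\subset\Sigma$ satisfying Theorem~\ref{T:main}(1). For each balanced $c$, the limit~\eqref{eq:cS} exists, is independent of $\Omega'$, and
\[
\lim_{\delta\to0}2\delta^{-2}c(S)=c(\En).
\]
\end{theorem}

Throughout the section, constants may depend on the model but not on $\delta$. We put $\iota:=\delta^{1/4}$.

\subsection{The metric and the energy condition}
Let $W^\iota(u,v,y):=W(u+\iota v,v+\iota u,y)$. Fix $0\leq\chi\in C_c^\infty(\{|t|,|x|<1\})$ equal to $1$ near $w=0$. Define
\begin{equation}\label{eq:metric}
g:=g_\eta+\phi\,\Pi,\qquad\Pi:=z^{-2}\big(2\sigma-(n-2)\bb\big),\qquad\phi:=-\frac{\delta^2}{2n}\,\chi(w)\,W^\iota(w/\delta,y).
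\end{equation}
The function $\phi$ is supported in a fixed compact set $\mathcal K\subset M$. Its derivatives of order at most one in $w$, and of any fixed order in $y$, are $O(\delta)$. Its second derivatives in $w$ are bounded.

\begin{proposition}\label{P:DEC}
There is $K>0$ such that, with $\eta=K\delta$, the metric $g$ is admissible for all small $\delta$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:star}, only the energy condition on $\mathcal K$ needs proof. The constants in this proof are independent of $\eta$ as well. We have $\partial^2\phi=\Theta+O(\delta)$, where
\[
\Theta:=-\frac\chi{2n}\big(W^\iota_{uu}\,\de u^2+2W^\iota_{uv}\,\de u\,\de v+W^\iota_{vv}\,\de v^2\big).
\]
Let $d:=\chi\,(W_{uu}+W_{uv}+W_{vv})\geq0$, with $W$ evaluated at the point used to define $\phi$. By the chain rule, each of $\chi W^\iota_{uu}$, $\chi W^\iota_{uv}$, $\chi W^\iota_{vv}$ lies between $\iota^2d$ and $2d$.

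The stress tensor is quasilinear in the metric. Hence
\begin{equation}\label{eq:T}
T_g=T_{g_\eta}+\mathcal P+O\big((\eta+\delta)d\big)+O(\delta),
\end{equation}
where $\mathcal P$ is the second-order part of the Einstein tensor linearized at $g_0$, evaluated on $\Theta\otimes\Pi$.

The second-order part of the linearized Ricci tensor of a perturbation $k$ is
\[
\tfrac12\big(\partial^c\partial_ak_{bc}+\partial^c\partial_bk_{ac}-\partial^c\partial_ck_{ab}-\partial_a\partial_b\tr k\big).
\]
Traces refer to $g_0$. Since $\tr\Pi=4$, in our case this equals
\[
-(n-2)\Theta-\tfrac12(\tr\Theta)\,\Pi-2\Theta=-n\mathring\Theta-(\tr\Theta)\,g_0,
\]
where $\mathring\Theta:=\Theta-\frac12(\tr\Theta)z^{-2}\bb$. Reversing the trace, we obtain
\[
\mathcal P=-n\mathring\Theta+\tfrac n2(\tr\Theta)\,g_0=\tfrac\chi2\big(W^\iota_{uu}\,\de u^2+W^\iota_{vv}\,\de v^2\big)-\chi\,z^2\cosh^2t\;W^\iota_{uv}\,g_0 .
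\]

Let $X,X'$ be future causal for $g_0$, of unit Riemannian norm. The three numbers $\de u(X)\de u(X')$, $\de v(X)\de v(X')$ and $-g_0(X,X')$ are non-negative. They cannot all vanish, for then $X'$ would be parallel to $X$ and $\de u(X)=\de v(X)=0$. By compactness, $\mathcal P(X,X')\geq c_0\iota^2d$ on $\mathcal K$, for some $c_0>0$.

Now let $X,X'$ be unit vectors that are future causal for $g$. They are within $O(\eta+\delta)$ of vectors as above. Lemma~\ref{L:star}(2) gives $T_{g_\eta}(X,X')\geq c_1\eta$ on $\mathcal K$, with $c_1>0$. So~\eqref{eq:T} yields
\[
T_g(X,X')\geq c_1\eta-C\delta+\big(c_0\delta^{1/2}-C(\eta+\delta)\big)d .
\]
It suffices to take $K>C/c_1$ and then $\delta$ small.
\end{proof}

From now on $\eta=K\delta$. In particular $\|\Omega^2(g-g_0)\|_{C^1}=O(\delta)$, and $\partial_t$ is timelike on $\slab$.

\subsection{Existence of extremal graphs}
On $\slab$ write $z^2g=\bb+\sigma+k$, and put $\kappa:=(k,z\partial k)$. Let $w:Y\to\R^2$ have small gradient and graph in $\slab$. The graph is spacelike. Its area element is $\A_g(w)\,\de\mm$, where $\A_g(w)$ is a smooth function of $y$, $w$, $\nabla w$ and $k(w,y)$. For the metric $g_0$,
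\begin{equation}\label{eq:A0}
\A_{g_0}(w)=1+\tfrac12\langle\nabla u,\nabla v\rangle+O\big((|w|+|\nabla w|)^4\big).
\end{equation}

Let $\mathsf E_u:=z^n\operatorname{div}(z^{-n}\partial\A_g/\partial\nabla u)-\partial\A_g/\partial u$, and define $\mathsf E_v$ likewise. The graph has zero mean curvature if and only if $\NN_g(w):=2z(\mathsf E_v,\mathsf E_u)$ vanishes. Expanding the divergence shows that
\begin{equation}\label{eq:F}
\NN_g(w)=\mathcal F\big(y,Jw,\kappa(w,y)\big),
\end{equation}
where $\mathcal F$ is smooth up to $\partial Y$. The function $\mathcal F$ does not depend on $g$, nor on the component $x$ of $w$. By~\eqref{eq:A0}, $\NN_{g_0}(0)=0$ and the linearization of $\NN_{g_0}$ at $0$ is $zL$.

We first solve the equation formally at infinity, as in~\cite{GrW}.

\begin{lemma}\label{L:formal}
There are maps $P_i^e:\overline Y\to\R^2$, smooth in $(e,y)$ for $e\in\R^2$ near $0$, such that $P_i^0=0$, $P_i^e=\psi_ie$ on $\partial Y$, and $z^{-n}\NN_{g_0}(P_i^e)$ is smooth in $(e,y)$ up to $\partial Y$. They are supported in four fixed disjoint compact subsets of $\overline Y$.
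\end{lemma}

\begin{proof}
Use coordinates $(z,\vartheta)\in[0,1)\times S^{n-1}$. At $z=0$, the components of $\NN_{g_0}(w)$ are constant multiples of those of $\partial\A_{g_0}/\partial w_z$. Since $\A_{g_0}$ is even in $w_z$, the map $w=\psi_i(\vartheta)e$ satisfies $\NN_{g_0}(w)=O(z)$.

Adding $z^je_j(\vartheta)$ to $w$, with $j\geq2$, changes $\NN_{g_0}(w)$ by
\[
j(j-1-n)\,z^{j-1}\,\mathsf M(e,\vartheta)\,e_j+O(z^j).
\]
The matrix $\mathsf M$ comes from $\partial^2\A_{g_0}/\partial w_z^2$ at the boundary. It is smooth and equals the identity for $e=0$. We can therefore choose $e_2,\dots,e_n$ in turn so that $\NN_{g_0}(w)=O(z^n)$. These coefficients are smooth, vanish for $e=0$, and are supported in $\supp\psi_i$. A cutoff in $z$ completes the construction.
\end{proof}

Let $P_i:=P_i^e$, with $e=\delta(1,\iota)$ for $i=1,2$ and $e=\delta(\iota,1)$ for $i=3,4$. Put $P_I:=\sum_{i\in I}P_i$. As $\delta\to0$, Lemma~\ref{L:formal} gives
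\begin{equation}\label{eq:P}
\delta^{-1}P_I\to\dot P_I\ \text{ in }C^\infty(\overline Y),\qquad\delta^{-1}\NN_{g_0}(P_I)\to zL\dot P_I\ \text{ in }z^nC^\infty(\overline Y)\subset\Z,
\end{equation}
where $\dot P_I=\sum_{i\in I}\dot P_i$. By Lemma~\ref{L:linear}, $\dot P_I-\omega_I^0\in\X$.

\begin{proposition}\label{P:graphs}
There is $r_0>0$ such that the following holds for each $I$ and all small $\delta$. Let $\mathcal B_I$ be the set of pairs $(s,\xi)\in\R\times\X$ with $\|\xi\|_\X\leq r_0$ for which the graph of $P_I+\xi+(s,s)$ is an extremal surface.
\begin{enumerate}
\item Every $(s,\xi)\in\mathcal B_I$ satisfies $\|\xi\|_\X\leq C\delta$.
\item For any $s_0<s_1$, the set $\mathcal B_I\cap\{s_0\leq s\leq s_1\}$ has a compact connected subset that meets both $\{s=s_0\}$ and $\{s=s_1\}$.
\item Exactly one element of $\mathcal B_I$ has $s=0$. The corresponding map $w_I$ satisfies $\delta^{-1}(w_I-P_I)\to\omega_I-\dot P_I$ in $\X$.
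\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1.} Frozen coefficients.
Consider the map $(\xi,\hat\kappa)\mapsto\mathcal F(\,\cdot\,,J(P_I+\xi),\hat\kappa)$ on a fixed small ball of $\X\times\Z$. By~\eqref{eq:P}, its value at the origin is $O(\delta)$ in $\Z$. Since $\Z$ is an ideal in $C^{0,1/2}$, Taylor's formula shows that the map takes values in $\Z$, with first and second derivatives bounded uniformly in $\delta$. Its derivative in $\xi$ at the origin is $zL+O(\delta)$.

By Lemma~\ref{L:linear} and the contraction principle, there is $r_0>0$ with the following property. If $\delta+\|\hat\kappa\|_\Z$ is small, the map has exactly one zero $\xi=\Xi(\hat\kappa)$ with $\|\xi\|_\X\leq r_0$. This zero depends continuously on $\hat\kappa$, and
\begin{equation}\label{eq:Xi}
\|\Xi(\hat\kappa)\|_\X\leq C(\delta+\|\hat\kappa\|_\Z).
\end{equation}
We take $r_0$ so small that all the graphs considered are spacelike and lie in $\{|t|<1/2\}$.

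\smallskip
\textbf{Step 2.} Proof of (1) and (2).
For $\|\xi\|_\X\leq r_0$, let $\kappa_{s,\xi}$ be the restriction of $\kappa$ to the graph of $P_I+\xi+(s,s)$. The bounds on $g_\eta$ and on $\phi$ give, uniformly in $s$,
\[
|\kappa_{s,\xi}|\leq C\delta\,z^{n+1},\qquad z|\nabla\kappa_{s,\xi}|\leq C(\delta+\|\xi\|_\X)\,z^{n+1}.
\]
In the second bound we used that the terms $\partial_w^2\phi$ are multiplied by $\nabla w$. By interpolation,
\begin{equation}\label{eq:kappa}
\|\kappa_{s,\xi}\|_\Z\leq C\delta^{1/2}(\delta+\|\xi\|_\X)^{1/2}.
\end{equation}
By the Arzel\`a--Ascoli theorem and the gain in the weight, the functions $\kappa_{s,\xi}$ form a precompact subset of $\Z$. Their pointwise continuity in $(s,\xi)$ therefore implies continuity in $\Z$.

So $(s,\xi)\mapsto\Xi(\kappa_{s,\xi})$ is continuous and compact. For small $\delta$, it takes values in the ball of radius $r_0/2$. By~\eqref{eq:F} and elliptic regularity, its fixed-point set is $\mathcal B_I$. At a fixed point, \eqref{eq:Xi} and~\eqref{eq:kappa} give~(1).

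The Leray--Schauder continuation theorem~\cite{LS} states that a compact homotopy of maps from a closed ball into its interior has a continuum of fixed points joining the two ends of the parameter interval. This is~(2).

\smallskip
\textbf{Step 3.} The rescaled equation.
We claim that the maps $\xi\mapsto\delta^{-1}\NN_g(P_I+\delta\xi)$ converge to $\xi\mapsto\mathcal R_I(\dot P_I-\omega_I^0+\xi)$, together with their first derivatives, uniformly on bounded subsets of $\X$. We split $\NN_g$ into three terms.

First, $\delta^{-1}\NN_{g_0}(P_I+\delta\xi)\to zL(\dot P_I+\xi)$, by~\eqref{eq:P} and the bounds in Step~1.

Second, $(\NN_{g_\eta}-\NN_{g_0})(w)$ is $\eta z^{n+1}$ times a function of $(y,Jw)$ with uniformly bounded derivatives. That function vanishes at $Jw=0$, because $\{w=0\}$ is totally geodesic for both metrics. After rescaling, this term is $O(\eta)$.

Third, the derivative of the area density with respect to $\phi$ equals $n$ when $\eta$, $\phi$ and $\nabla w$ vanish. By~\eqref{eq:metric},
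\begin{equation}\label{eq:lagr}
\delta^{-2}(\A_g-\A_{g_\eta})(\delta\omega)\longrightarrow-\tfrac12W(\omega,y)
\end{equation}
locally smoothly as functions of $(y,\omega,\nabla\omega)$. These functions vanish for $y$ outside a fixed compact subset of $Y$. Taking Euler--Lagrange expressions gives $\delta^{-1}(\NN_g-\NN_{g_\eta})(\delta\omega)\to z(W_v,W_u)(\omega,\cdot\,)$. The claim follows.

\smallskip
\textbf{Step 4.} Proof of (3).
Existence follows from~(2). By~(1), every solution with $s=0$ has the form $P_I+\delta\xi$ with $\|\xi\|_\X\leq C$. The map $\mathcal R_I$ is the sum of an isomorphism and a compact map, so it is proper on closed bounded sets. By Step~3, all such $\xi$ converge to $\omega_I-\dot P_I$, the only zero of the limiting map.

The differential of the limiting map is invertible at this zero. By the convergence of the derivatives, the rescaled maps are injective on a fixed neighborhood of it when $\delta$ is small. This gives uniqueness.
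\end{proof}

We denote the graph of $w_I$ by $\gamma_I$, and the components of $w_I$ in the coordinates $(t,x)$ by $t_I,x_I$.

\subsection{The boundary regions}\label{Ss:regions}
Let $\varsigma:=(1-\iota)/(1+\iota)$. Choose $\mathsf e\in C^\infty(\overline Y;[-1,1])$ equal to $1$ on the supports of $\psi_1,\psi_2$ and to $-1$ on those of $\psi_3,\psi_4$. Choose $j\in C_c^\infty(\R)$ with $|j'|\leq1$ and $j(x)=x$ for $0\leq x\leq\max_i\max\psi_i$. Choose $j_0\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$. Put
\[
\mathsf t(x,y):=\varsigma\delta\,\mathsf e(y)\,j(x/\delta),\qquad\mathsf t_I(x,y):=\mathsf t(x,y)+j_0(x)\big(t_I(y)-\mathsf t(x_I(y),y)\big).
\]
On $\partial Y$ we have $x_I=\frac12\delta(1+\iota)\sum_{i\in I}\psi_i$ and $t_I=\mathsf t(x_I,\cdot\,)$. Thus $\mathsf t_I=\mathsf t$ for $y\in\partial Y$.

For small $\delta$ we have $|\partial_x\mathsf t_I|\leq\varsigma$ and $|\mathsf t_I|+|\nabla_y\mathsf t_I|\leq C\delta$. So the squared length of $\de t-\de\mathsf t_I$ for $z^2g$ is at most $-1+\varsigma^2+C\delta<0$. The hypersurface $\{t=\mathsf t_I\}\cup\{o_+,o_-\}$ is therefore spacelike. It contains $\gamma_I$ and coincides with $\{\tau=0\}$ near $o_\pm$.

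Its boundary $\Sigma$ does not depend on $I$. It is a smooth, compact, connected, spacelike hypersurface of $\R\times S^n$, and hence a Cauchy surface. Define
\[
E:=(\Sigma\cap\{x<0\})\cup\{o_-\},\qquad A_i:=\Sigma\cap\{0\leq x<\tfrac12\delta(1+\iota)\psi_i(y)\}.
\]
Then $E_I=(\Sigma\cap\{x<x_I(y)\})\cup\{o_-\}$ is a ball with smooth boundary $\partial E_I=\partial\gamma_I$. The part of $\{t=\mathsf t_I\}$ where $x\leq x_I(y)$ gives the required homology between $E_I$ and $\gamma_I$.

\subsection{Uniqueness of the extremal surfaces}

\begin{proposition}\label{P:unique}
For small $\delta$, every extremal surface $\Gamma$ with $\partial\Gamma\subset\partial E_I$ equals $\gamma_I$.
\end{proposition}

\begin{proof}
Arguing on each component, we may assume that $\Gamma$ is connected. We identify an element of $\mathcal B_I$ with its graph $\gamma$, and write $x_\gamma(y)$ for its $x$-component. Call $\gamma$ \emph{separated} if:
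\begin{itemize}
\item no point of $\overline\gamma$ is causally related to a point of $\overline\Gamma$;
\item $x<x_\gamma(y)$ for every $(t,x,y)\in\overline\Gamma\cap\slab$.
\end{itemize}
The set $\overline\Gamma\cap\slab$ is compact, because $o_\pm\notin\overline\Gamma$. Hence being separated is an open condition in $\mathcal B_I$.

\smallskip
\textbf{Step 1.} We have $\partial\Gamma\neq\emptyset$, and every $\gamma$ with large $s$ is separated.

The second condition clearly holds for large $s$. For such $s$, the surface $\gamma$ is close to $o_+$. All its $\tau$-translates $\gamma^a$, $a\in\R$, then have closures disjoint from $\overline\Gamma\cup\mathcal K$. They are extremal, since $g=g_\eta$ is static outside $\mathcal K$.

Consider the set of $a$ such that some point of $\overline{\gamma^a}$ causally precedes a point of $\overline\Gamma$. It is non-empty, closed and bounded above. Let $a_*$ be its maximum. Since $\ll$ is open, Lemma~\ref{L:contact} applies to $\gamma^{a_*}$ and $\Gamma$. It gives a causal curve in $\partial M$ from $\partial\gamma^{a_*}$ to $\partial\Gamma$. In particular, $\partial\Gamma\neq\emptyset$.

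Both $\partial\gamma$ and $\partial E_I$ are close to $\{\tau=0\}$, while their distance in $S^n$ is close to $\pi/2$. It follows that $a_*<0$. So no point of $\overline\gamma$ precedes a point of $\overline\Gamma$. Reversing time completes the step.

\smallskip
\textbf{Step 2.} A limit $\gamma\in\mathcal B_I$ of separated surfaces is separated, provided that its parameter $s$ is positive.

We first check that no causal curve in $\partial M$, not even a constant one, joins $\partial\gamma$ and $\partial E_I$. By causal convexity, such a curve stays in the chart~\eqref{eq:chart}. There it satisfies $|\dot y|,|\dot x|\leq|\dot t|$. Both endpoints lie on $\{t=t_I(y)\}$, and $t_I$ has Lipschitz constant $O(\delta)<1$. So $t$ is constant along the curve, and the curve is constant. This is impossible, since $\partial\gamma$ is $\partial E_I$ shifted by $s$ in the direction $x$.

Passing to the limit, $\overline\gamma$ and $\overline\Gamma$ are chronologically unrelated, and $x\leq x_\gamma(y)$ on $\overline\Gamma\cap\slab$. By Lemma~\ref{L:contact}, applied in both orders, a causal relation between them can only be a common point in $M$.

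Suppose there is such a point. Lemma~\ref{L:touch}, with the timelike hypersurface $\{x=x_\gamma(y)\}$, shows that the closed set $\gamma\cap\Gamma$ is open in $\gamma$. Then $\gamma\subset\Gamma$ and $\partial\gamma\subset\partial E_I$, which is false. This proves the first condition. The second follows, since a point of $\slab$ with $x=x_\gamma(y)$ is causally related to $\overline\gamma$ along a $t$-line.

\smallskip
\textbf{Step 3.} Conclusion.

Apply Proposition~\ref{P:graphs}(2) with $s_0=0$ and $s_1$ large. In the resulting continuum, the separated surfaces with $s>0$ form a non-empty, proper, open subset. By connectedness, this subset is not closed. By Step~2, its closure contains a surface with $s=0$, which is $\gamma_I$ by Proposition~\ref{P:graphs}(3).

Hence $\Gamma$ and $\gamma_I$ are chronologically unrelated, and $x\leq x_I(y)$ on $\Gamma\cap\slab$. The same argument with negative $s$ gives $x\geq x_I(y)$. As the $t$-lines are timelike, we get $\Gamma\cap\slab\subset\gamma_I$.

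This intersection is non-empty, because $\partial\Gamma\neq\emptyset$. Since $\gamma_I$ lies in the interior of $\slab$ and the two surfaces have the same dimension, $\Gamma\cap\gamma_I$ is open and closed in both. Thus $\Gamma=\gamma_I$.
\end{proof}

\subsection{Convergence of the areas}

\begin{proof}[Proof of Theorem~\ref{T:realization}]
By Proposition~\ref{P:DEC}, Section~\ref{Ss:regions} and Proposition~\ref{P:unique}, only the statements about $c(S)$ remain.

\smallskip
\textbf{Step 1.} Removal of the cutoff.
Near any $y\in\overline Y$ there is an index $i$ such that $P_I=P_i$ for $i\in I$ and $P_I=0$ for $i\notin I$. Since $c$ is balanced, every function $\Psi$ satisfies
\begin{equation}\label{eq:cancel}
\sum_Ic_I\,\Psi(y,P_I(y),\nabla P_I(y))=0 .
\end{equation}

Let $D_\lambda(w):=\{y:\Omega'(w(y),y)\geq\lambda\}$. The ratio $\Omega'/z$ is smooth and positive, and $w_I-P_I=O(z^{n+1/2})$. So the symmetric difference of $D_\lambda(w_I)$ and $D_\lambda(P_I)$ lies in the set
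\[
\{y:|\Omega'(P_I(y),y)-\lambda|\leq C\lambda^{n+3/2}\},
\]
whose $\mm$-measure is $O(\lambda^{3/2})$. In~\eqref{eq:cS} we may therefore integrate $\A_g(w_I)$ over $D_\lambda(P_I)$.

By~\eqref{eq:cancel}, $\sum_Ic_I\int_{D_\lambda(P_I)}\A_{g_\eta}(P_I)\,\de\mm=0$. Moreover, $\A_g(w_I)-\A_{g_\eta}(P_I)=O(z^{n-1/2})$ is $\mm$-integrable. So the limit~\eqref{eq:cS} exists and equals
\[
c(S)=\sum_Ic_I\int_Y\big(\A_g(w_I)-\A_{g_\eta}(P_I)\big)\,\de\mm ,
\]
which does not involve $\Omega'$.

\smallskip
\textbf{Step 2.} The limit $\delta\to0$.
Write $\mathsf q(w):=\langle\nabla u,\nabla v\rangle$. The function $\A_{g_\eta}$ is even in $(w,\nabla w)$, and it converges smoothly to $\A_{g_0}$ up to $\partial Y$. By Proposition~\ref{P:graphs}(1),
\[
\delta^{-2}\big|\A_{g_\eta}(w_I)-\A_{g_\eta}(P_I)\big|\leq Cz^{n-1/2}.
\]
By~\eqref{eq:A0}, \eqref{eq:P} and Proposition~\ref{P:graphs}(3), the quotient $\delta^{-2}(\A_{g_\eta}(w_I)-\A_{g_\eta}(P_I))$ converges pointwise to $\frac12(\mathsf q(\omega_I)-\mathsf q(\dot P_I))$. Adding~\eqref{eq:lagr} and using dominated convergence, we get
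\[
2\delta^{-2}c(S)\longrightarrow\int_Y\sum_Ic_I\big(\mathsf q(\omega_I)-W(\omega_I,y)-\mathsf q(\dot P_I)\big)\,\de\mm .
\]
As in~\eqref{eq:cancel}, $\sum_Ic_I\mathsf q(\dot P_I)=0$. The limit is therefore $c(\En)$.
\end{proof}

\section{Consequences for entropy inequalities}\label{S:applications}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Apply Theorem~\ref{T:realization} to the model of Theorem~\ref{T:model}, and put $Z:=2\alpha^{-1}\delta^{-2}$. A balanced $c$ annihilates $I\mapsto|I|$. By~\eqref{eq:Gvam}, $Z\,c(S)$ tends to $c(\vam)$ if we first let $\delta\to0$, then $\alpha\to0$, and finally let the parameter $\ve$ in the definition of $G$ tend to zero. The balanced families form a finite-dimensional space, so the convergence is uniform on $\{\sum_I|c_I|\leq1\}$.
\end{proof}

\subsection{The holographic entropy cone}
Consider a finite graph with non-negative edge weights and six marked vertices $E,A_1,\dots,A_4,O$. Let $S(I)$ be the least total weight of the edges leaving a vertex set whose marked vertices are exactly $E$ and the $A_i$ with $i\in I$. By~\cite{Cone}, these functions are the restrictions to the sets $E_I$ of the vectors of the five-party holographic entropy cone.

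The next fact is known, see~\cite{ZCJ}. We include a proof by the contraction method of~\cite{Cone}.

\begin{proposition}\label{P:static}
Inequality~\eqref{eq:ingleton} holds on the holographic entropy cone.
\end{proposition}

\begin{proof}
The inequality reads $\sum_{I\in\mathcal L}S(I)\geq\sum_{I\in\mathcal L'}S(I)$, where
\[
\mathcal L=\{12,13,14,23,24\},\qquad\mathcal L'=\{1,2,34,123,124\}.
\]
Define $\pi:2^{\mathcal L}\to2^{\mathcal L'}$ by $\pi(\emptyset)=\emptyset$, $\pi(\mathcal L)=\mathcal L'$ and the following table.
\[
\begin{array}{c|l|l}
\text{size}&\text{special sets and their images}&\text{image of all other sets}\\\hline
1&\{14\},\{24\}\mapsto\{124\}&\{123\}\\
2&\{13,23\}\mapsto\{34,123\}&\{123,124\}\\
 &\{14,24\}\mapsto\{34,124\}&\\
3&\{12,13,14\}\mapsto\{1,123,124\}&\{34,123,124\}\\
 &\{12,23,24\}\mapsto\{2,123,124\}&\\
4&\text{supersets of }\{12,23,24\}\mapsto\{2,34,123,124\}&\{1,34,123,124\}
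\end{array}
\]
The map $\pi$ preserves size and inclusion. So it sends adjacent sets to adjacent sets, and does not increase the Hamming distance. It also sends $\{I\in\mathcal L:i\in I\}$ to $\{I\in\mathcal L':i\in I\}$ for each $i$.

Choose optimal vertex sets $C_I$ for $I\in\mathcal L$. For $I'\in\mathcal L'$, let $C'_{I'}$ consist of the vertices $\nu$ with $I'\in\pi(\{I\in\mathcal L:\nu\in C_I\})$. This set competes in the definition of $S(I')$. Each edge is cut by at most as many sets $C'_{I'}$ as sets $C_I$. Summing over the edges gives the inequality.
\end{proof}

The Zhang--Yeung inequality~\cite{ZY} reads
\begin{equation}\label{eq:ZY}
2\,\MI(1:2)\leq\MI(3:4)+\MI(3:12)+3\,\MI(1:2|3)+\MI(1:2|4).
\end{equation}
It holds for the Shannon entropies of any four finite random variables. By averaging, it also holds after conditioning on a fifth.

\begin{corollary}[Failure of the conjecture]\label{C:false}
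In every dimension $n+2\geq4$, there is a smooth asymptotically anti-de Sitter spacetime satisfying the dominant energy condition whose HRT entropies violate both~\eqref{eq:ingleton} and~\eqref{eq:ZY}. In particular, HRT entropies need not satisfy the inequalities of the holographic entropy cone.
\end{corollary}

\begin{proof}
For the set function $\vam$ we have $\MI(1:2)=\MI(3:12)=1$ and $\MI(3:4)=\MI(1:2|3)=\MI(1:2|4)=0$. So~\eqref{eq:ingleton} becomes $1\leq0$, and~\eqref{eq:ZY} becomes $2\leq1$. Apply Theorem~\ref{T:main} with $\ve$ small, and recall Proposition~\ref{P:static}.
\end{proof}

\subsection{Only strong subadditivity survives}
A set function is \emph{submodular} if all the quantities $\MI(J:J'|K)$ formed with it are non-negative. We use the following published result. Every submodular function on the subsets of $\{1,2,3,4\}$ is the sum of:
\begin{itemize}
\item a function of the form $I\mapsto m_0+\sum_{i\in I}m_i$;
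\item the function $S$ of a weighted graph as above;
\item a non-negative combination of the six relabelings of $\vam$.
\end{itemize}
This combines the list of extreme submodular functions of four variables, due to Promislow and Young~\cite{PY}, with the representation of the remaining extreme functions by cuts, due to \v Zivn\'y, Cohen and Jeavons~\cite{ZCJ}. In~\cite{ZCJ}, the V\'amos function appears in the form $\vam(I)-|I|-1$.

\begin{corollary}\label{C:classification}
Fix $n\geq2$ and let $c$ be balanced. Suppose that $c(S)\geq0$ holds on the holographic entropy cone, and also in the spacetimes of Theorem~\ref{T:main} for every labeling of $A_1,\dots,A_4$. Then $c$ is a non-negative combination of instances of strong subadditivity.
\end{corollary}

\begin{proof}
By Theorem~\ref{T:main}, $c$ is non-negative on every relabeling of $\vam$. It vanishes on functions of the first type above, and it is non-negative on those of the second type. Hence it is non-negative on all submodular functions. Farkas' lemma concludes the proof.
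\end{proof}

\begin{remark}[Scope of the results]\label{R:scope}
As in~\cite{GHH}, our regions are adjacent. Individual entropies diverge, and we compute only balanced combinations of the $S(E_I)$. The regions $A_i$ have cusps, but their own entropies do not enter the violated inequalities. We do not address the variant of the conjecture in which every region is a whole component of the conformal boundary.

The matter in our examples is constrained only by the dominant energy condition. We do not derive it from a Lagrangian, and we do not claim that the spacetimes are dual to states of a particular field theory. In particular, Corollary~\ref{C:false} does not decide whether~\eqref{eq:ZY} holds for von Neumann entropies.
\end{remark}

\end{document}
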